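\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\hs}{\mathcal H^{d-1}}
\newcommand{\as}{\mathcal A}
\newcommand{\ds}{\mathcal D}
\newcommand{\gs}{\mathcal G}
\newcommand{\En}{\mathcal E_n}
\newcommand{\Eb}{\mathcal E^{el}}
\newcommand{\Es}{\mathcal E^{s}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cut}{\operatorname{Cut}}
\newcommand{\dn}{\operatorname{dist}_n}

\title[Conductance of percolation networks]
{Large deviations for the conductance of percolation networks\\ and Griffith's fracture energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
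\begin{abstract}
We determine the large deviations of the effective conductance of a cube of side $n$ in a supercritical percolation network on $\Z^d$, $d\ge2$. The lower deviations have speed $n^{d-1}$. Their rate function is given by a free discontinuity problem of Griffith type, in which the stiffness is the homogenized conductivity and the toughness is the surface tension of percolation. Conditionally on a low conductance, the potential develops a macroscopic crack of least energy. The proof rests on a lattice version of the transfer of jump from the theory of brittle crack growth. We also prove that the upper deviations admit a convex rate function with speed $n^d$.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

This paper computes the exponential rate of the probability that a large random resistor network conducts less, or more, than homogenization predicts. The lower deviations turn out to be governed by the bulk and surface energies of the variational theory of brittle fracture of Francfort and Marigo \cite{FM}, although nothing in the network can break.

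Grimmett and Kesten \cite{GK} studied three quantities attached to a box with independent edge weights: the passage time, the maximal flow and the electrical resistance. Rate functions are now available for the first two: see Kesten \cite{Ke} and Basu, Ganguly and Sly \cite{BGS} for passage times, and Rossignol and Th\'eret \cite{RT} and Dembin and Th\'eret \cite{DT} for flows. For the third, the law of large numbers is a result of homogenization theory \cite{JKO}, and the limit conductivity is positive in the whole supercritical phase \cite{CC,GM}. Gaussian fluctuations have been proved for uniformly elliptic networks \cite{BSW,Ro}. For the degenerate networks considered here, Armstrong and Dario \cite{AD} bounded the homogenization error with stretched exponential tails. To the best of our knowledge, the existence of a rate function was open for both tails.

In order to state the result, let the edges of $\Z^d$ carry i.i.d.\ conductances with values in $\{0\}\cup[a,1]$, where $a>0$. Assume that the probability $p$ of a positive conductance satisfies $p_c<p<1$, where $p_c$ is the critical value of bond percolation. Bernoulli percolation is the case $a=1$. Let $n^{d-2}\kappa_n$ be the effective conductance between two opposite faces of $[0,n]^d$, so that $\kappa_n$ converges to the homogenized conductivity $\sigma$. Let $\tau(\nu)$ be the surface tension of percolation in the direction $\nu$. For a function $u$ of class $SBV$ with jump set $S(u)$, put
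$$
\Eb(u):=\sigma\int|\nabla u|^2\,dy,\qquad \Es(u):=\int_{S(u)}\tau(\nu_u)\,d\hs .
$$
Let $\as$ be the class of such functions on the unit cube with boundary values $0$ and $1$ on the two faces, a jump on these faces being counted in $S(u)$ (see Section \ref{model}). For $0\le\lambda\le\sigma$ let
\begin{equation}\label{defI}
I(\lambda):=\min\{\Es(u)\,:\,u\in\as,\ \Eb(u)\le\lambda\}.
\end{equation}

Our main result (Theorem \ref{main}) asserts the following facts, for every $d\ge2$:
\begin{itemize}
\item[(a)] $\kappa_n$ satisfies a large deviation principle with speed $n^{d-1}$ and rate function $I$, and
$$
\lim_n n^{1-d}\log\PP(\kappa_n\le\lambda)=-I(\lambda)\qquad\text{for }0<\lambda\le\sigma;
$$
\item[(b)] for $0<\lambda<\sigma$, conditionally on $\kappa_n\le\lambda$, the electric potential approaches the set of minimizers of \eqref{defI};
\item[(c)] for every $\beta>0$ the least Griffith energy is a free energy, namely
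$$
\lim_n n^{1-d}\log\EE\, e^{-\beta n^{d-1}\kappa_n}=-\min_{u\in\as}\{\beta\Eb(u)+\Es(u)\}.
$$
\end{itemize}
The function $I$ is comparable to $(\sigma-\lambda)^{(d-1)/d}$, so it is not convex (Lemma \ref{rate}). For the other tail we prove that $n^{-d}\log\PP(\kappa_n\ge\lambda)$ has a finite negative limit whenever $\lambda$ lies strictly between $\sigma$ and the largest possible conductance of an edge (Theorem \ref{uppertail}).

The main difficulty is the upper bound in (a). In the Wulff construction of Cerf \cite{Ce1,Ce2} and Bodineau \cite{Bo}, whose general scheme we follow, the macroscopic object is a set bounded by an interface. Here we are only given a function with moderate energy. Its limit may jump on an arbitrary rectifiable set which disconnects nothing, and we have to recover from this the full cost $\tau$ of a closed surface.

The same obstacle arises in fracture, where it is removed by the transfer of jump of Francfort and Larsen \cite{FL}. We start from the discrete form of this idea, developed by Giacomini and Ponsiglione \cite{GP1}, \cite[Proposition 4.2]{GP2} for finite elements. Near a jump of the limit, a well chosen level set of the discrete function gives a separating interface which follows the mesh and lies almost entirely in the discrete crack. The jump of a competitor can then be moved onto such an interface by reflection.

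We use both halves of this idea, with the closed edges in the role of the discrete crack. The first gives the upper bound (Proposition \ref{transf1}) and the second the lower bound (Proposition \ref{transf2}). The two bounds do not match automatically, because a surface with a vanishing proportion of holes may conduct perfectly well. Lemma \ref{holes} shows that such a surface is, on the exponential scale, as unlikely as a surface without holes. We must also prove that homogenization persists in the bulk for configurations as unlikely as $e^{-Mn^{d-1}}$ (Proposition \ref{compact}).

The plan of the paper is the following. Section \ref{prel} collects notation and known results, and Section \ref{model} describes the network and the limit energy. In Section \ref{blocks} we set up a coarse graining. Section \ref{transfer} contains the transfer of jump, and Section \ref{bulk} the compactness and lower semicontinuity result. The main theorem is proved in Section \ref{result}, and the upper deviations are treated in Section \ref{upper}.

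\section{Notations and Preliminaries}\label{prel}

We gather here the notation and the known results on which we rely.

\medskip\noindent{\bf Basic notation.}
\begin{itemize}
\item[-] $|A|$ is the Lebesgue measure of $A$, $\#A$ its cardinality, and $\hs$ the Hausdorff measure;
\item[-] an edge is a pair $\{x,y\}\subset\Z^d$ with $|x-y|=1$, and paths and connectedness in $\Z^d$ refer to these edges;
\item[-] $x,y\in\Z^d$ are $*$-adjacent if $|x-y|_\infty=1$;
\item[-] $D_iv(x):=v(x+e_i)-v(x)$, and $\lfloor y\rfloor$ is the componentwise integer part of $y\in\R^d$;
\item[-] $C,c$ are positive constants which depend only on $d$ and on the law of the conductances, unless otherwise stated.
\end{itemize}

\medskip\noindent{\bf SBV functions.}
We follow \cite{AFP}. For $u\in SBV(A)$ we write $\nabla u$ for the approximate gradient, $S(u)$ for the jump set, $\nu_u$ for its normal and $u^+>u^-$ for the traces. The space $SBV^2(A)$ is defined by $\nabla u\in L^2$ and $\hs(S(u))<\infty$. In the next three statements $A$ is a bounded open box. They are taken from \cite[Theorems 4.7, 4.8, 5.22]{AFP}, \cite[Theorem 3.1, Remark 3.2]{CT} and \cite[Theorem 4.1]{CCS} respectively.

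\begin{theorem}\label{ambrosio}
Let $q>1$ and let $u_k\in SBV(A)$, with $\|u_k\|_\infty+\|\nabla u_k\|_q+\hs(S(u_k))$ bounded. Along a subsequence, $u_k\to u\in SBV(A)$ in $L^1$, $\nabla u_k\rightharpoonup\nabla u$ in $L^q$, and for every norm $\tau$
$$
\int_{S(u)}\tau(\nu_u)\,d\hs\le\liminf_k\int_{S(u_k)}\tau(\nu_{u_k})\,d\hs .
$$
\end{theorem}

\begin{theorem}\label{density}
Let $u\in SBV^2(A)\cap L^\infty(A)$ and let $\tau$ be a norm. There are sets $\Sigma_k$, each the intersection of $A$ with a finite union of closed $(d-1)$-simplices, and equibounded functions $w_k\in W^{2,\infty}(A\setminus\Sigma_k)$, such that $w_k\to u$ and $\nabla w_k\to\nabla u$ in $L^2$, and
$$
\limsup_k\int_{\Sigma_k}\tau(\nu)\,d\hs\le\int_{S(u)}\tau(\nu_u)\,d\hs .
$$
\end{theorem}

\begin{theorem}\label{korn}
For every $w\in SBV^2(A)$ there are $V\subseteq A$ and $z\in H^1(A;\R^d)$ such that $z=we_1$ on $A\setminus V$, $|V|\le C_A\hs(S(w))^{d/(d-1)}$ and $\|\nabla z+\nabla z^T\|_2\le C_A\|\nabla w\|_2$.
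\end{theorem}

\medskip\noindent{\bf Percolation.}
We use the following standard facts.
\begin{itemize}
\item[(P1)] Decreasing events are positively correlated (Harris' inequality, see \cite{Gr}).
\item[(P2)] Consider uniformly bounded random variables with a fixed range of dependence, indexed by $O(n^d)$ points of $\Z^d$. For $\eps>0$ and large $n$, their sum exceeds its mean by $\eps n^d$ with probability at most $e^{-cn^d}$, with $c>0$ independent of $n$ (Hoeffding's inequality).
\item[(P3)] If $p>p_c$, then with probability tending to $1$ as $K\to\infty$, all open paths of diameter at least $K$ in a given cube of side $7K$ are connected to each other inside that cube \cite{GM,Pi,PP}.
\item[(P4)] Let $H\subset\Z^d$ be finite and $*$-connected. Let $\hat H$ be the union of $H$ and of the finite components of $\Z^d\setminus H$. Let $\partial H$ be the set of points outside $\hat H$ which are $*$-adjacent to $H$, or equivalently to $\hat H$. Then $\partial H$ is connected \cite[Lemma 2.23]{Ke}, \cite{Ti}.
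\end{itemize}
Let $H,H'$ be as in (P4), disjoint and not $*$-adjacent. Then $H$ together with its $*$-neighbours lies in a single component of $\Z^d\setminus H'$, and vice versa. Consequently
\begin{equation}\label{nested}
\hat H\subsetneq\hat H',\qquad\text{or}\qquad\hat H'\subsetneq\hat H,\qquad\text{or}\qquad(\hat H\cup\partial H)\cap\hat H'=\emptyset .
\end{equation}

\section{The network and the limit energy}\label{model}

\noindent{\bf The network.}
Let $d\ge2$ and $0<a\le1$. The conductances $\omega_e$ are i.i.d.\ with values in $\{0\}\cup[a,1]$. An edge is \emph{open} if $\omega_e>0$, and \emph{closed} otherwise. We always assume $p:=\PP(\omega_e>0)\in\,]p_c,1[$. For $U\subseteq\R^d$ and $v:\Z^d\to\R$ let
$$
\ds(v,U):=\sum_{e=\{x,y\}\subset U}\omega_e|v(x)-v(y)|^2,\qquad \En(v):=n^{2-d}\ds(v,[0,n]^d).
$$
Let $\as_n$ be the set of all $v:\Z^d\to[0,1]$ with $v=0$ on $\{x_1\le0\}$ and $v=1$ on $\{x_1\ge n\}$. The normalized effective conductance is
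$$
\kappa_n:=\min\{\En(v)\,:\,v\in\as_n\}.
$$
We set $\Om:=\,]0,1[^d$ and $\Om':=\,]-1,2[\times]0,1[^{d-1}$. Note that $n^{2-d}\ds(v,n\Om')\le\En(v)$ for $v\in\as_n$.

A vertex $x$ is \emph{$r$-linked} if an open path joins it to a vertex $y$ with $|x-y|_\infty\ge r$. The energy does not determine the potential on small clusters. We therefore compare $v\in\as_n$ with $u\in L^1(\Om')$ by means of
$$
\dn(v,u):=\int_{\{y\in\Om'\,:\,\lfloor ny\rfloor\text{ is $\sqrt n$-linked}\}}|v(\lfloor ny\rfloor)-u(y)|\,dy .
$$
Clearly $\dn(v,u)\le\dn(v,u')+\|u-u'\|_1$.

\medskip\noindent{\bf The bulk energy.}
Let $T_x$ be the shift of configurations by $x$, and let $\omega_i:=\omega_{\{0,e_i\}}$. A random variable $\psi$ is \emph{local} if it is bounded and depends on finitely many edges. We put $D_i\psi:=\psi\circ T_{e_i}-\psi$. For $\xi\in\R^d$, let $h^\xi\in L^2(\PP;\R^d)$ be the projection of $(\sqrt{\omega_i}\,\xi_i)_i$ on the orthogonal complement of $\{(\sqrt{\omega_i}\,D_i\psi)_i:\psi\text{ local}\}$. By the symmetries of the lattice there is a number $\sigma$ such that
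\begin{equation}\label{sigma}
\EE[h^\xi\cdot h^\zeta]=\sigma\,\xi\cdot\zeta,\qquad
\sigma|\xi|^2=\inf_{\psi\text{ local}}\EE\sum_i\omega_i(\xi_i+D_i\psi)^2 .
\end{equation}
This is the homogenized conductivity. It is positive because $p>p_c$ \cite{CC,GM}.

\medskip\noindent{\bf The surface energy.}
A \emph{cube with normal $\nu$} is an open cube $Q\subset\R^d$ with two faces orthogonal to the unit vector $\nu$. If $\bar x$ is its centre, we call $(x-\bar x)\cdot\nu$ the \emph{height} of $x$. We denote by $\Pi$ the half-space of nonnegative heights, and by $Q^\pm$ the upper and lower halves of $Q$. A \emph{crossing} of $Q$ is a path $x_0,\dots,x_k$, $k\ge2$, with
$$
x_0\in\Pi\setminus Q,\qquad x_1,\dots,x_{k-1}\in Q,\qquad x_k\notin\Pi\cup Q .
$$
Let $\Cut(Q)$ be the decreasing event that no crossing is open. It occurs if and only if there is a \emph{separating set}, that is, a set $E\subset\Z^d$ which agrees with $\Pi$ outside $Q$, and such that no open edge with an endpoint in $Q$ joins $E$ to its complement. Indeed, on $\Cut(Q)$ we can take for $E\cap Q$ the vertices reached from $\Pi\setminus Q$ by open paths through $Q$.

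\begin{lemma}\label{tension}
The limit $\tau(\nu):=\lim_{L\to\infty}-L^{1-d}\log\PP(\Cut(Q))$ exists, uniformly over the cubes $Q$ with side $L$ and normal $\nu$.
\end{lemma}

\begin{proof}
Let $Q,Q'$ have normal $\nu$ and sides $L'\gg L\gg1$. In the midplane of $Q'$ take a grid of mesh $L+4\sqrt d$ aligned with $Q$. For each grid point choose an integer translate $Q_i$ of $Q$ centred within distance $\sqrt d$ of it, and keep those contained in $Q'$. There are at most $(L'/L)^{d-1}$ of them.

On $\bigcap_i\Cut(Q_i)$, let $E$ agree in each $Q_i$ with a separating set for $Q_i$, and elsewhere with the half-space of $Q'$. Consider the edges which have an endpoint in $Q'$, have an endpoint outside $\bigcup_iQ_i$, and lie within distance $\sqrt d+1$ of the midplane. If these are all closed, then $E$ is separating for $Q'$. By (P1),
$$
-\log\PP(\Cut(Q'))\le-(L'/L)^{d-1}\log\PP(\Cut(Q))+C\big(L'^{\,d-1}/L+LL'^{\,d-2}\big).
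$$
We divide by $L'^{\,d-1}$, take the supremum over $Q'$ and let $L'\to\infty$. Then we take the infimum over $Q$ and let $L\to\infty$.
\end{proof}

The function $\tau$ is the surface tension of the Wulff construction. It is known that for $p_c<p<1$ its one-homogeneous extension is a norm: see \cite[Chapter 11]{Ce2}, and also \cite{Wo}.

\medskip\noindent{\bf The rate function.}
The admissible potentials are
$$
\as:=\{u\in SBV^2(\Om')\,:\,0\le u\le1,\ u=0\text{ on }\{y_1<0\},\ u=1\text{ on }\{y_1>1\}\}.
$$
We define $\Eb$, $\Es$ and $I$ as in the Introduction, and set $I:=+\infty$ outside $[0,\sigma]$.

\begin{lemma}\label{rate}
The minimum in \eqref{defI} is attained. On $[0,\sigma]$ the function $I$ is continuous and strictly decreasing, and
\begin{equation}\label{scaling}
c\,(\sigma-\lambda)^{\frac{d-1}d}\le I(\lambda)\le C(\sigma-\lambda)^{\frac{d-1}d}.
\end{equation}
\end{lemma}

\begin{proof}
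Let $u_0\in\as$ be equal to $y_1$ in $\Om$. Replacing $u_0$ by $0$ in a subcube of $\Om$ of volume $1-\lambda/\sigma$ gives the upper bound in \eqref{scaling}. By Theorem \ref{ambrosio} the minimum is attained and $I$ is lower semicontinuous. Being nonincreasing, $I$ is right continuous on $[0,\sigma[$.

For the lower bound, let $u\in\as$ and apply Theorem \ref{korn} to $w:=u-u_0$ in $\Om'$. If $|V|>1$, then $\Es(u)\ge c$, which is enough. Otherwise $z$ vanishes on a set of measure at least $1$, and Korn's inequality gives $\|z\|_2\le C\|\nabla w\|_2$. Let $\zeta(y_1)\in[0,1]$ be smooth, supported in $]-1,2[$ and equal to $1$ on $[0,1]$. Since $\zeta'z=0$ outside $V$,
$$
\Big|\int_\Om\partial_1w\Big|\le\Big|\int_{\Om'}\zeta'z_1\Big|+\int_V(|\partial_1w|+|\partial_1z_1|)\le C|V|^{1/2}\|\nabla w\|_2 .
$$
Hence $\|\nabla u\|_2^2=1+2\int_\Om\partial_1w+\|\nabla w\|_2^2\ge1-C|V|$, and \eqref{scaling} follows.

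Now let $u$ be a minimizer for $\lambda$. If $\Eb(u)<\lambda$, left continuity at $\lambda$ is clear. If $\Eb(u)=\lambda>0$, we replace $u$ by $0$ in a ball of small radius $r$ in $\Om$ on which $\nabla u\not\equiv0$. This lowers $\Eb$ strictly and adds at most $Cr^{d-1}$ to $\Es$, so left continuity holds again.

Finally let $\lambda<\lambda'\le\sigma$. Then $\Es(u)>0$, and we can take $\bar y\in\Om'$ in the support of the restriction of $\hs$ to $S(u)$. As $d\ge2$, there are smooth functions $\zeta$ with values in $[0,1]$ which vanish near $\bar y$, equal $1$ outside a small ball, and have $\|\nabla\zeta\|_2$ arbitrarily small. We replace $u$ by $\zeta u$ if $\bar y_1<1$, and by $1-\zeta(1-u)$ otherwise. The new function belongs to $\as$, has bulk energy at most $\lambda'$, and has strictly smaller surface energy. Thus $I(\lambda')<I(\lambda)$.
\end{proof}

\section{The coarse graining}\label{blocks}

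We use a block construction in the manner of Pisztora \cite{Pi}. Blocks are indexed by points $b\in\Z^d$, which we call \emph{sites} to distinguish them from the vertices of the network. For an integer $K\ge1$ let
$$
B_b:=Kb+[0,K[^d,\qquad B_b^+:=Kb+[-3K,4K[^d .
$$
The site $b$ is \emph{good} if $B_b$ contains a $K$-linked vertex, and if any two $K$-linked vertices of $\bigcup_{|b'-b|_\infty\le1}B_{b'}$ are joined by an open path in $B_b^+$. Otherwise it is \emph{bad}. A \emph{bad cluster} is a $*$-connected component of bad sites.

The state of $b$ depends only on the edges in $B_b^+$, so sites congruent modulo $7$ are independent. A given finite set $H$ therefore consists of bad sites with probability at most $\pi^{\#H}$, where $\pi:=\PP(0\text{ is bad})^{7^{-d}}$. By (P3) and the existence of an infinite open cluster, $\pi\to0$ as $K\to\infty$. There are at most $\alpha^k$ $*$-connected sets of $k$ sites containing a given site, with $\alpha=\alpha(d)$. We fix $K$ once and for all so that $\alpha\pi\le e^{-3}$. In particular, all bad clusters are almost surely finite.

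\begin{lemma}\label{peierls}
Let $\Lambda$ be a finite set of sites and let $k\ge1$. Let $Z(\Lambda,k)$ be the total cardinality of the bad clusters which meet $\Lambda$ and have at least $k$ elements. Then
$$
\EE\,e^{Z(\Lambda,k)}\le\exp(e^{-k}\#\Lambda).
$$
\end{lemma}

\begin{proof}
We sum over all families of pairwise disjoint finite $*$-connected sets $H$ which meet $\Lambda$ and have $\#H\ge k$. This gives
$$
\EE\,e^{Z(\Lambda,k)}\le\prod_H\big(1+(e\pi)^{\#H}\big)\le\exp\Big(\#\Lambda\sum_{j\ge k}e^{-2j}\Big),
$$
and the last sum is at most $e^{-k}$.
\end{proof}

For a finite bad cluster $H$ let $U_H:=\bigcup\{B_b^+:b\in\hat H\cup\partial H\}$. Its $\ell^\infty$-diameter is at most $9K\#H$.

\begin{lemma}\label{contour}
The following vertices are all joined to each other by open paths in $U_H$:
\begin{itemize}
\item[(a)] the $K$-linked vertices in the blocks of $\partial H$;
\item[(b)] the vertices in the blocks of $\hat H$ from which an open path leaves $U_H$.
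\end{itemize}
\end{lemma}

\begin{proof}
The sites of $\partial H$ are good, and they form a connected set by (P4). This proves the claim for the vertices in (a). Given a path as in (b), let $y$ be its first vertex whose block $b$ is not in $\hat H$. Then $b\in\partial H$, and the path up to $y$ lies in $U_H$. The rest of the path leaves $B_b^+$, so $y$ is one of the vertices in (a).
\end{proof}

\section{The transfer of jump}\label{transfer}

We first show that allowing few holes in a cut hardly changes its probability. Counting all possible positions of the holes would lose a logarithm in the exponent. As in Zhang's estimate on the size of cutsets \cite{Zh}, we use the coarse graining to confine them to a set of surface order.

\begin{lemma}\label{holes}
Let $Q_i$ be finitely many cubes with sides $L_i\ge1$, and let $G:=\bigcap_i\Cut(Q_i)$. Let $G^m$ be the event that $G$ occurs after closing at most $m$ edges. Then for every $\theta\in\,]0,1[$
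$$
\PP(G^m)\le(C/\theta)^m\exp\Big(C\theta\sum_iL_i^{d-1}\Big)\,\PP(G)^{1-\theta}.
$$
\end{lemma}

\begin{proof}
On $G$, call a closed edge \emph{pivotal} if opening it destroys $G$, and let $N$ be the number of pivotal edges. Let $\Lambda$ be the set of sites $b$ such that $Kb+[-4K,5K]^d$ meets some $\partial Q_i$. Then $\#\Lambda\le C\sum_iL_i^{d-1}$. We claim that on $G$
\begin{equation}\label{pivotal}
N\le C_0\big(\#\Lambda+Z(\Lambda,1)\big),\qquad C_0:=2dK^d .
\end{equation}

Let $\{x,y\}$ be pivotal for $\Cut(Q_i)$, with $x\in B_b$ and $b\notin\Lambda$. Then $Kb+[-4K,5K]^d\subset Q_i$. Both $x$ and $y$ are joined by open paths to the complement of $Q_i$, but they are not joined to each other inside $Q_i$. Hence their blocks are bad, and belong to one bad cluster $H$.

Suppose that $H$ does not meet $\Lambda$. Then $Kb'+[-4K,5K]^d\subset Q_i$ for all $b'\in H$ by connectedness, and for all $b'\in\hat H$ by convexity. So $U_H\subset Q_i$, and Lemma \ref{contour} joins $x$ to $y$ inside $Q_i$. This contradiction proves \eqref{pivotal}.

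The events $G$ and $G^m$ depend only on which edges of a finite set are open. Given such a pattern in $G^m$, we close a set $F$ of least cardinality that makes $G$ occur. In the new pattern every edge of $F$ is pivotal. The ratio of the old probability to the new one is $(p/(1-p))^{\#F}\le(1-p)^{-m}$. For $s\in\,]0,1[$, a set of $N$ elements has at most $s^{-m}(1+s)^N$ subsets with at most $m$ elements. Therefore
$$
\PP(G^m)\le\big(s(1-p)\big)^{-m}\,\EE[1_Ge^{sN}].
$$
We take $s:=\theta/C_0$. By H\"older's inequality, \eqref{pivotal} and Lemma \ref{peierls},
$$
\EE[1_Ge^{sN}]\le\PP(G)^{1-\theta}\,\EE[1_Ge^{N/C_0}]^\theta\le\PP(G)^{1-\theta}e^{2\theta\#\Lambda},
$$
which gives the conclusion.
\end{proof}

We can now pass from the jump of a limit function to cuts in the network.

\begin{proposition}\label{transf1}
Let $u\in\as$, $\lambda\ge0$ and $\eps>0$. For every sufficiently small $\delta>0$
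$$
\limsup_nn^{1-d}\log\PP\big(\exists\,v\in\as_n:\ \En(v)\le\lambda,\ \dn(v,u)\le\delta\big)\le-\Es(u)+\eps .
$$
\end{proposition}

\begin{proof}
In this proof $C$ may depend also on $u$ and $\lambda$. Choose $\gamma>0$ so that the part of $S(u)$ where $u^+-u^-<\gamma$ has surface energy less than $\eps/2$. Let $\eta\in\,]0,\frac14[$.

At $\hs$-a.e.\ point of $S(u)$, the blow-up of $u$ takes the values $u^\pm$ on two half-spaces, the set $S(u)$ has an approximate tangent plane, and $\tau(\nu_u)$ has a Lebesgue point. By the Vitali--Morse covering theorem we find finitely many cubes $Q_i$ with disjoint closures in $\Om'$, centred at such points, whose sides $r_i$, normals $\nu_i$ and traces $u_i^\pm$ satisfy
\begin{gather}
\sum_i\tau(\nu_i)r_i^{d-1}\ge\Es(u)-\frac\eps2,\qquad\sum_ir_i^{d-1}\le\hs(S(u))+1,\label{cover1}\\
u_i^+-u_i^-\ge\gamma,\qquad r_i\le\gamma^2\eta^2,\qquad\int_{Q_i^\pm}|u-u_i^\pm|\,dy\le\gamma\eta^2r_i^d.\label{cover2}
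\end{gather}
Let $\delta\le\gamma\eta^2\min_ir_i^d$ and $L_i:=nr_i$. Let $n$ be large, and let $v$ be as in the statement. We close three families of edges.

\smallskip\noindent\emph{The level sets.}
Let $\mathcal O_i$ be the set of open edges with an endpoint in $nQ_i$. Let $m_i(t)$ be the number of those which join $\{v>t\}$ to $\{v\le t\}$. The discrete coarea formula reads
$$
\int_\R m_i(t)\,dt=\sum_{\{x,y\}\in\mathcal O_i}|v(x)-v(y)| .
$$
By the Cauchy--Schwarz inequality we can thus choose $t_i\in\,]u_i^-+\frac\gamma3,u_i^+-\frac\gamma3[$ with
$$
\sum_im_i(t_i)\le\frac C\gamma\Big(\sum_iL_i^d\Big)^{1/2}(\lambda n^{d-2})^{1/2}\le C\eta n^{d-1}.
$$
We close the edges counted by $m_i(t_i)$.

\smallskip\noindent\emph{The horizontal layers.}
Call a vertex $x\in nQ_i^\pm$ \emph{wrong} if it is $\sqrt n$-linked and $|v(x)-u_i^\pm|\ge\gamma/3$. By \eqref{cover2} and the choice of $\delta$, each half cube contains at most $6\eta^2L_i^d+CL_i^{d-1}$ wrong vertices. Consider the layers of $nQ_i^+$ with heights in $]k-1,k]$, for integers $1\le k\le\eta L_i$. One of them contains at most $8\eta L_i^{d-1}$ wrong vertices. We select a layer of $nQ_i^-$ in the same way, and close all edges at the wrong vertices of these two layers.

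\smallskip\noindent\emph{The lateral boundary.}
We close all edges at the vertices which lie within distance $1$ of $\partial(nQ_i)$ and have height in $[-\eta L_i,\eta L_i]$. There are at most $C\eta L_i^{d-1}$ such edges.

\smallskip
Suppose that a crossing of $nQ_i$ is still open. Its endpoints have heights above $\eta L_i$ and below $-\eta L_i$. So it visits both selected layers, and all its vertices are $\sqrt n$-linked. Its vertices in these layers are not wrong, whence $v>t_i$ at one of them and $v<t_i$ at another. It must then use an edge counted by $m_i(t_i)$, which is impossible.

We have shown that $\bigcap_i\Cut(nQ_i)$ occurs after closing at most $C\eta n^{d-1}$ edges. The events $\Cut(nQ_i)$ are independent for large $n$. By Lemmas \ref{tension} and \ref{holes} and by \eqref{cover1}, the upper limit in the statement is at most
$$
C\eta\log(C/\theta)+C\theta-(1-\theta)\big(\Es(u)-\eps/2\big).
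$$
It remains to choose first $\theta$ and then $\eta$ small enough.
\end{proof}

Conversely, the jump of a given function can be moved onto random cuts.

\begin{proposition}\label{transf2}
For every $u\in\as$ and $\eps>0$
$$
\liminf_nn^{1-d}\log\PP\big(\kappa_n\le\Eb(u)+\eps\big)\ge-\Es(u).
$$
Moreover there is $c_\eps>0$ such that for large $n$
\begin{equation}\label{volume}
\PP(\kappa_n\ge\sigma+\eps)\le e^{-c_\eps n^d}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta>0$. We compose $u$ with an affine map close to the identity which fixes the centre of $\Om$, expands the first variable and contracts the others. The resulting function $\hat u$ is defined on an open box containing $\overline\Om$. It equals $0$ near $\{y_1\le0\}$ and $1$ near $\{y_1\ge1\}$.

Let $w_k$ be given by Theorem \ref{density} for $\hat u$. Let $\zeta(y_1)$ be a cut-off function supported in $]0,1[$ and equal to $1$ outside these two neighbourhoods. For large $k$, the function $w:=\zeta w_k+(1-\zeta)\hat u$ equals $0$ near $\{y_1\le0\}$ and $1$ near $\{y_1\ge1\}$. It is $C^1$ with bounded gradient outside $\Sigma:=\Sigma_k$, and we may assume that
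$$
\sigma\int_\Om|\nabla w|^2\,dy\le\Eb(u)+\eta,\qquad\int_\Sigma\tau(\nu)\,d\hs\le\Es(u)+\eta .
$$
Fix $\Xi\in C_c^\infty(\Om;\R^d)$ with $\|\Xi-\nabla w\|_{L^2(\Om)}\le\eta$. Since $h^\xi$ is linear in $\xi$, there is a local $\R^d$-valued $\psi$ such that
$$
\EE\sum_i\omega_i(\xi_i+\xi\cdot D_i\psi)^2\le(\sigma+\eta)|\xi|^2\qquad\text{for all }\xi\in\R^d .
$$

Choose finitely many small cubes $Q_j$ with disjoint closures, such that $\Sigma$ coincides near $\overline{Q_j}$ with the midplane of $Q_j$, and such that $\Sigma':=\overline\Sigma\setminus\bigcup_jQ_j$ satisfies $\hs(\Sigma')\le\eta$. Let $G_n$ be the event that every $\Cut(nQ_j)$ occurs, and that all edges within distance $1$ of $n\Sigma'$ are closed. For large $n$ there are at most $C\eta n^{d-1}$ such edges. By (P1) and Lemma \ref{tension},
\begin{equation}\label{probG}
\liminf_nn^{1-d}\log\PP(G_n)\ge-\Es(u)-C\eta .
\end{equation}

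On $G_n$, let $E_j$ be a separating set for $nQ_j$. Let $w_j^+$ and $w_j^-$ be the Lipschitz functions obtained near $\overline{Q_j}$ by even reflection of $w$ from the upper and from the lower side of the midplane. We define
$$
v^0(x):=\begin{cases}w_j^+(x/n)&\text{if }x\in nQ_j\cap E_j,\\ w_j^-(x/n)&\text{if }x\in nQ_j\setminus E_j,\\ w(x/n)&\text{otherwise,}\end{cases}
\qquad v(x):=v^0(x)+\frac1n\,\Xi(x/n)\cdot\psi\circ T_x .
$$
Vertices of $n\Sigma'$ are isolated, so their values do not affect the energy. If the cubes are small, $v$ has the required boundary values, and $\kappa_n\le\En(v)$ by truncation.

Along every open edge $v^0$ varies by at most $\|\nabla w\|_\infty/n$. Moreover $nD_iv^0$ approaches $\partial_iw$ locally uniformly away from $\Sigma$ and from the cubes. We take the cubes so small that their total volume is negligible compared with $\eta^2/(1+\|\nabla w\|_\infty+\|\Xi\|_\infty)^2$. The triangle inequality then gives, on $G_n$ and for large $n$,
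$$
\En(v)^{1/2}\le X_n^{1/2}+2\eta,\qquad
X_n:=n^{-d}\sum_{x,i}\Big[\omega_i\big(\Xi_i(x/n)+\Xi(x/n)\cdot D_i\psi\big)^2\Big]\circ T_x .
$$
By (P2), we have $X_n\le(\sigma+\eta)\|\Xi\|_2^2+\eta$ outside an event of probability $e^{-c'n^d}$, with $c'>0$ independent of $n$. This probability is negligible compared with $\PP(G_n)$. The first assertion follows from \eqref{probG} by letting $\eta\to0$. The same construction with $w=y_1$ and $\Sigma=\emptyset$ gives \eqref{volume}.
\end{proof}

\section{Compactness and lower semicontinuity}\label{bulk}

In this section we single out configurations whose complement is negligible at surface order, and along which potentials with bounded energy converge to an element of $\as$. We fix $q:=2d/(d+1)$. Then $1<q<2$, and $W^{1,q}(\Om)$ embeds compactly in $L^2(\Om)$.

For each $\eps>0$ fix $\varphi\in C_c^\infty(\Om;[0,1])$ with $\int_\Om(1-\varphi)\le\eps$. Let $R$ be a multiple of $K$. An \emph{$R$-box} is a set $Q=Rz+[0,R[^d$ with $z\in\Z^d$, and we put $\varphi_Q(x):=\varphi(x/R-z)$. We say that $Q$ is \emph{$(\xi,\eps)$-typical} if there is a function $g$ on $Q\cap\Z^d$, vanishing at the vertices which are not $R$-linked, such that
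\begin{gather}
\sum g^2\le R^{d-3/2},\label{typ1}\\
\ds(v,Q)\ge-2\sum gv-(\sigma|\xi|^2+\eps)R^d\qquad\text{for all }v:\Z^d\to\R,\label{typ2}\\
\Big|\int_Q\big(g(\lfloor x\rfloor)w+\sigma\varphi_Q\,\xi\cdot\nabla w\big)\,dx\Big|\le\eps R^{d-d/q}\|\nabla w\|_{L^q(Q)}\quad\text{for all }w\in W^{1,q}(Q).\label{typ3}
\end{gather}
This property depends only on the edges within $\ell^\infty$-distance $R$ of $Q$. Let $\pi(\xi,\eps,R)$ be the probability that it fails.

\begin{lemma}\label{typical}
For all $\xi$ and $\eps$, we have $\pi(\xi,\eps,R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Consider the stationary current $j_i(x):=(\sqrt{\omega_i}\,h_i^\xi)\circ T_x$. It vanishes on closed edges. By the definition of $h^\xi$ it has zero divergence, and by \eqref{sigma} its mean is $\sigma\xi$. On open edges $j/\omega$ is an almost sure limit of gradients. On a finite open cluster it is therefore the gradient of a harmonic function, and so it vanishes.

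Let $Q=[0,R[^d$ and $g:=\sum_ij_iD_i\varphi_Q$. Then $g$ is supported in the infinite cluster. For large $R$, summation by parts gives
$$
\sum_{x,i}\varphi_Q(x+e_i)\,j_i(x)\,D_iv(x)=-\sum gv,
$$
where only edges in $Q$ contribute. In particular $\sum g=0$. By Young's inequality,
$$
\ds(v,Q)\ge-2\sum gv-\sum_{x\in Q}|h^\xi\circ T_x|^2 .
$$
The ergodic theorem shows that almost surely \eqref{typ2} holds for large $R$ and $\sum g^2=O(R^{d-2})$. It also shows that $y\mapsto Rg(\lfloor Ry\rfloor)$ converges to $\sigma\xi\cdot\nabla\varphi$ weakly in $L^2(\Om)$. This convergence is uniform against the test functions $W$ with $\int W=0$ and $\|\nabla W\|_q\le1$, which form a compact subset of $L^2(\Om)$. Integrating by parts and rescaling, we obtain \eqref{typ3} for large $R$.
\end{proof}

Let $\Lambda_n:=\Z^d\cap[-3n,3n]^d$ and $\ell_n:=\lfloor n^{1/(6d^2)}\rfloor$. Enumerate the triples $(\xi,\eps,R)$ with $\xi$ and $\eps$ rational. For $M>0$, let $\gs_n^M$ be the event on which:
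\begin{itemize}
\item[(i)] $Z(\Lambda_n,k)\le Mn^dk^{-6d^2}$ for all $1\le k\le\ell_n$;
\item[(ii)] for each of the first $k_n$ triples, the proportion of the $R$-boxes in $[-3n,3n]^d$ which are not $(\xi,\eps)$-typical is at most $\pi(\xi,\eps,R)+1/R$.
\end{itemize}
Here $k_n\to\infty$ so slowly that (ii) fails with probability at most $\exp(-n^{d-1/2})$ for large $n$. This is possible by (P2). If $M$ is large, Lemma \ref{peierls} and Markov's inequality show that each inequality in (i) fails with probability at most $\exp(-\frac M2n^dk^{-6d^2})\le\exp(-\frac M2n^{d-1})$. Thus for large $M$
\begin{equation}\label{tight}
\limsup_nn^{1-d}\log\big(1-\PP(\gs_n^M)\big)\le-M/2 .
\end{equation}

\begin{proposition}\label{compact}
For every $M$ there is $C_M$ with the following property. Along a sequence $n\to\infty$, take configurations in $\gs_n^M$ and functions $v_n\in\as_n$ with $\En(v_n)\le\lambda$. Then there are a subsequence and $u\in\as$ such that
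$$
\dn(v_n,u)\to0,\qquad\Eb(u)\le\lambda,\qquad\hs(S(u))\le C_M .
$$
\end{proposition}

\begin{proof}
In this proof $C$ may depend also on $M$ and $\lambda$, and we write $v$ for $v_n$. We fill the small bad clusters at the price of some integrability, as in \cite{AD}, and treat the large ones as cracks.

\smallskip\noindent\emph{Step 1: interpolation.}
A \emph{cavity} is a maximal set among the sets $\hat H$, where $H$ is a bad cluster with $\#H<\ell_n$. A site which lies in no cavity is \emph{solid} if it is good, and \emph{broken} otherwise. By \eqref{nested} the cavities are disjoint, and $\partial H$ consists of solid sites whenever $\hat H$ is a cavity. By (i), at most $2^{6d^2}Mn^{d-1}$ sites of $\Lambda_n$ are broken.

A \emph{cell} $P$ is either a cavity or a single solid site. If $P=\{b\}$ is solid, we put $\rho_P:=1$ and $U_P:=B_b^+$, and choose a $K$-linked vertex $x_P\in B_b$. If $P=\hat H$ is a cavity, we put $\rho_P:=\#H$, $U_P:=U_H$ and $x_P:=x_{\{b\}}$ for some $b\in\partial H$. For $b\in P$ we set
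$$
\bar v(b):=v(x_P),\qquad\rho(b):=\rho_P,\qquad f(b):=n\big(\ds(v,U_P)/\#P\big)^{1/2}.
$$
We have $\#P\le\rho_P^d$, and $U_P$ contains at most $C\rho_P^d$ vertices. If $x,y$ are joined by an open path in $U_P$, the Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{path}
n|v(x)-v(y)|\le C\rho(b)^df(b)\qquad\text{for }b\in P .
\end{equation}

Call $B_b$ \emph{intact} if none of the sites $b+s$, $s\in\{0,1\}^d$, is broken. On an intact block, let $\tilde v$ be the multilinear interpolation of the values $\bar v(b+s)$ at its corners. On the other blocks let $\tilde v:=0$. If two distinct cells are $*$-adjacent, then either both are solid, or one is a cavity $\hat H$ and the other is a site of $\partial H$. So the definition of good sites, Lemma \ref{contour} and \eqref{path} yield
\begin{equation}\label{interp}
n|\nabla\tilde v(y)|\le CF(b),\qquad n|v(x)-\tilde v(y)|\le CF(b),\qquad F(b):=\sum_s(\rho^df)(b+s),
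\end{equation}
whenever $B_b$ is intact, $y\in B_b$, and $x\in B_b$ is a $10K\rho(b)$-linked vertex.

\smallskip\noindent\emph{Step 2: compactness.}
Let $A$ be an open box with closure in $\Om'$, and let $n$ be large. The following sums run over the sites $b$ which are not broken and for which $Kb$ is a corner of a block meeting $nA$. The corresponding sets $U_P$ lie in $n\Om'$, and each vertex belongs to at most $9^d$ of them. Together with (i) this gives
\begin{equation}\label{moments}
\sum f^2\le Cn^d,\qquad\sum\rho^{4d^2}\le Cn^d+\sum_{k<\ell_n}k^{d+4d^2}Z(\Lambda_n,k)\le Cn^d .
\end{equation}
Let $u_n(y):=\tilde v(ny)$. Since $2q/(2-q)=2d$, H\"older's inequality and \eqref{interp} give
$$
\int_A|\nabla u_n|^q\,dy\le Cn^{-d}\sum(\rho^df)^q\le Cn^{-d}\Big(\sum f^2\Big)^{q/2}\Big(\sum\rho^{2d^2}\Big)^{1-q/2}\le C .
$$
The function $\tilde v$ takes values in $[0,1]$, and jumps only on the faces of blocks which are not intact. Hence $\hs(S(u_n)\cap A)\le C_M$. These bounds do not depend on $A$.

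By Theorem \ref{ambrosio} and a diagonal argument, along a subsequence $u_n\to u\in SBV(\Om')$ in $L^1$ and $\nabla u_n\rightharpoonup\nabla u$ in $L^q_{loc}$, with $\hs(S(u))\le C_M$. After rescaling, the blocks which are not intact cover a volume at most $C/n$ in $\Om'$. It follows that $u=0$ on $\{y_1<0\}$ and $u=1$ on $\{y_1>1\}$. Since $\sqrt n\ge10K\ell_n$ for large $n$, the second estimate in \eqref{interp} gives $\dn(v,u_n)\le C/n+|\Om'\setminus A|$. Thus $\dn(v_n,u)\to0$.

\smallskip\noindent\emph{Step 3: the bulk energy.}
Fix $A$ as above, rational $\xi$ and $\eps$, and a large multiple $R$ of $K$. Call an $R$-box $Q\subset nA$ \emph{usable} if it is $(\xi,\eps)$-typical, and if every site $b$ with $Kb\in\overline Q$ is not broken and satisfies $\rho(b)^d\le R^{1/2}$. In such a box $\tilde v\in W^{1,q}(Q)$ and $R\ge10K\rho$. By \eqref{interp} and \eqref{typ1},
$$
n\Big|\sum gv-\int_Qg(\lfloor x\rfloor)\tilde v\,dx\Big|\le CR^{\frac d2-\frac14}\Big(\sum_{Kb\in\overline Q}f(b)^2\Big)^{1/2}.
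$$
We apply \eqref{typ2} to $nv$ and \eqref{typ3} to $n\tilde v$, and sum over the usable boxes. By H\"older's inequality and Step 2 we obtain
\begin{equation}\label{sumboxes}
n^{2-d}\ds(v,nA)\ge2\sigma\int_A\chi_n\,\xi\cdot\nabla u_n\,dy-\sigma|\xi|^2|A|-C\eps-CR^{-1/4},
\end{equation}
where $\chi_n(y):=\sum_{Q\text{ usable}}\varphi_Q(ny)\in[0,1]$.

By \eqref{moments}, at most $CR^{-2d}n^d$ of the relevant sites have $\rho^d>R^{1/2}$. At most $Cn^{d-1}$ are broken, and each site affects at most $2^d$ boxes. In view of (ii),
$$
\limsup_n\int_A(1-\chi_n)\,dy\le C\big(\eps+\pi(\xi,\eps,R)+1/R\big).
$$
Recall that $\nabla u_n$ is bounded in $L^q(A)$. In \eqref{sumboxes} we let $n\to\infty$, then $R\to\infty$ using Lemma \ref{typical}, and then $\eps\to0$. We get
$$
\liminf_nn^{2-d}\ds(v_n,nA)\ge\sigma\int_A(2\xi\cdot\nabla u-|\xi|^2)\,dy .
$$
Adding over finitely many disjoint boxes gives $\sigma\int_{\Om'}(2\Xi\cdot\nabla u-|\Xi|^2)\le\lambda$ for rational step functions $\Xi$. By approximation this holds for all bounded measurable $\Xi$. Taking for $\Xi$ the truncations of $\nabla u$, we conclude that $\nabla u\in L^2$ and $\Eb(u)\le\lambda$.
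\end{proof}

\section{The large deviation result}\label{result}

We now combine the results of the last two sections. For $\lambda\in[0,\sigma]$, let $\mathcal M_\lambda$ be the set of minimizers of \eqref{defI}.

\begin{theorem}\label{main}
Let $d\ge2$, and let the conductances be i.i.d.\ with values in $\{0\}\cup[a,1]$, where $a>0$ and $p_c<\PP(\omega_e>0)<1$. Then the following facts hold.
\begin{itemize}
\item[(a)] The sequence $\kappa_n$ satisfies the large deviation principle on $\R$ with speed $n^{d-1}$ and rate function $I$. Moreover, for every $\lambda\in\,]0,\sigma]$,
\begin{equation}\label{limit}
\lim_nn^{1-d}\log\PP(\kappa_n\le\lambda)=-I(\lambda).
\end{equation}
\item[(b)] Let $\lambda\in\,]0,\sigma[$ and $\delta>0$. There is $c=c(\lambda,\delta)>0$ such that for large $n$
$$
\PP\Big(\exists\,v\in\as_n:\ \En(v)\le\lambda,\ \inf_{u\in\mathcal M_\lambda}\dn(v,u)>\delta\ \Big|\ \kappa_n\le\lambda\Big)\le e^{-cn^{d-1}}.
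$$
\item[(c)] For every $\beta>0$,
$$
\lim_nn^{1-d}\log\EE\,e^{-\beta n^{d-1}\kappa_n}=-\min_{u\in\as}\{\beta\Eb(u)+\Es(u)\}.
$$
\end{itemize}
\end{theorem}

\begin{proof}
Fix $\lambda\in[0,\sigma]$, $\eps>0$, $\delta>0$, and $M>2I(0)+2$ so large that \eqref{tight} holds. By Theorem \ref{ambrosio}, the set
$$
\mathcal K:=\{u\in\as\,:\,\Eb(u)\le\lambda,\ \hs(S(u))\le C_M\}
$$
is compact in $L^1(\Om')$. For each $u\in\mathcal K$, take $\delta_u\le\delta/2$ as in Proposition \ref{transf1}. We cover $\mathcal K$ with finitely many open balls of $L^1$, with centres $u_k\in\mathcal K$ and radii $\delta_{u_k}$. We claim that for large $n$, on $\gs_n^M$,
\begin{equation}\label{claim}
\text{every $v\in\as_n$ with $\En(v)\le\lambda$ satisfies $\dn(v,u_k)\le\delta_{u_k}$ for some $k$.}
\end{equation}
Otherwise we apply Proposition \ref{compact} to a sequence of counterexamples. Its limit belongs to $\mathcal K$, hence to one of the balls, which is a contradiction.

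Let us prove (a). We have $\Es(u_k)\ge I(\lambda)$ for all $k$. Using \eqref{claim}, \eqref{tight} and Proposition \ref{transf1}, and letting $\eps\to0$, we find
\begin{equation}\label{upperbound}
\limsup_nn^{1-d}\log\PP(\kappa_n\le\lambda)\le-I(\lambda).
\end{equation}
On the other hand, Proposition \ref{transf2} applied to an element of $\mathcal M_\lambda$ gives, for every $\eps>0$,
\begin{equation}\label{lowerbound}
\liminf_nn^{1-d}\log\PP(\kappa_n<\lambda+\eps)\ge-I(\lambda).
\end{equation}
Since $I$ is continuous on $[0,\sigma]$, these two estimates imply \eqref{limit}.

The large deviation upper bound for closed sets follows from \eqref{upperbound}, \eqref{volume} and the monotonicity of $I$. For the lower bound we write
$$
\PP(|\kappa_n-\lambda|<\eps)=\PP(\kappa_n<\lambda+\eps)-\PP(\kappa_n\le\lambda-\eps).
$$
As $I$ is strictly decreasing, \eqref{upperbound} and \eqref{lowerbound} show that the last term is negligible compared with the previous one. This proves (a).

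Let us come to (b). Let $\mathcal K'$ be the set of elements of $\mathcal K$ at $L^1$-distance at least $\delta/2$ from $\mathcal M_\lambda$. By compactness and lower semicontinuity there is $c\in\,]0,\frac13[$ such that $\Es\ge I(\lambda)+3c$ on $\mathcal K'$. We choose the covering with $\eps=c$. If $v$ is as in (b), the centre $u_k$ in \eqref{claim} belongs to $\mathcal K'$. By Proposition \ref{transf1} and \eqref{tight}, such a $v$ exists with probability at most $\exp(-(I(\lambda)+2c-o(1))n^{d-1})$. We conclude by dividing by $\PP(\kappa_n\le\lambda)$ and using \eqref{limit}.

Finally, $0\le\kappa_n\le2^{d-1}$. By (a) and Varadhan's lemma, the limit in (c) equals $-\min_\lambda\{\beta\lambda+I(\lambda)\}$. By \eqref{defI} and $I(\sigma)=0$, this is the right-hand side of (c).
\end{proof}

\section{The upper deviations}\label{upper}

By \eqref{volume}, the upper deviations are invisible at speed $n^{d-1}$. We show here that they have a rate function at speed $n^d$. As in \cite{BGS}, we select by the pigeonhole principle many configurations with the same coarse behaviour, and assemble them. Let $\bar\omega$ be the essential supremum of $\omega_e$.

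\begin{theorem}\label{uppertail}
Under the assumptions of Theorem \ref{main}, the limit
$$
J(\lambda):=\lim_n-n^{-d}\log\PP(\kappa_n\ge\lambda)
$$
exists for every $\lambda\in\,]0,\bar\omega[$. The function $J$ is finite and convex, and $J(\lambda)>0$ for $\lambda>\sigma$.
\end{theorem}

\begin{proof}
Let $J^-\le J^+$ be the lower and upper limits. They are nondecreasing. They are finite, because $\kappa_n\ge\lambda$ if all conductances in the cube are at least $\lambda$. We shall prove that for $\lambda_1,\lambda_2\in\,]0,\bar\omega[$ and $t\in[0,1]$
\begin{equation}\label{convex}
J^+(\lambda)\le tJ^-(\lambda_1)+(1-t)J^-(\lambda_2)\qquad\text{if }\lambda<t\lambda_1+(1-t)\lambda_2 .
\end{equation}
Then $J(\lambda):=\sup_{\lambda'<\lambda}J^+(\lambda')$ is convex, hence continuous, and $J(\lambda)\le J^-(\lambda)\le J^+(\lambda)\le J(\lambda+)$. Together with \eqref{volume}, this proves the theorem.

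Fix $\lambda\in\,]0,\bar\omega[$ and a small $\eps>0$. Constants may now depend on $\lambda$. The energy of a current $j$ on the open edges is $\sum j_e^2/\omega_e$. If $\kappa_k\ge\lambda$, Thomson's principle gives a current of intensity $k^{d-1}$ between the two faces of $[0,k]^d$, with energy at most $k^d/\lambda$. Let $Y:=\{0,\dots,k\}^{d-1}$. The \emph{profile} $\mu_s\in\R^Y$ lists the values of this current on the edges from $\{s\}\times Y$ to $\{s+1\}\times Y$. For large $k$ there are $s<\eps k$ and $s'\ge(1-\eps)k$ such that $\mu_s$ and $\mu_{s'}$ belong to
$$
\mathcal P:=\Big\{\mu\in\R^Y\,:\,\sum\mu=k^{d-1},\ \sum\mu^2\le2k^{d-1}/(\lambda\eps)\Big\}.
$$

The set $\mathcal P$ can be split into a number of classes independent of $k$, in such a way that two profiles in one class differ by the divergence of a current $\phi$ on $Y$ with $\sum\phi^2\le\eps^3k^{d+1}$. To see this, expand in eigenfunctions of the graph Laplacian of $Y$. The least value of $\sum\phi^2$ is the sum of the squared coefficients of the difference divided by the eigenvalues. For $T$ large in terms of $\eps$ and $\lambda$, the eigenvalues above $Tk^{-2}$ contribute at most $\eps^3k^{d+1}/2$. The other positive eigenvalues are at least $ck^{-2}$, and their number is bounded independently of $k$. It suffices to discretize the corresponding coefficients.

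Two profiles $\mu,\mu'$ in one class can be joined through a \emph{junction} made of $h:=\lceil\eps^2k\rceil$ consecutive copies of $Y$ with all edges open. We use the current $\phi/h$ in each copy, and the linear interpolation of $\mu$ and $\mu'$ between the copies. The energy in the junction is at most
$$
C\big(hk^{d-1}/\eps+\eps^3k^{d+1}/h\big)\le C\eps k^d .
$$

By the pigeonhole principle we can fix $s$, $s'$ and two classes so that the following event has probability at least $\PP(\kappa_k\ge\lambda)/(C_\eps k^2)$: the piece $[s,s'+1]\times Y$ carries a current of energy at most $k^d/\lambda$ whose end profiles lie in these classes. We line up independent copies of this event, alternately reflected in the first variable, and separate them by junctions. In the reflected copies we reverse the current. Facing profiles then lie in the same class.

At most $n/((1-2\eps)k)+1$ pieces are needed to cross the column $[0,n]\times Y$. Choose $k$ large along a sequence which realizes $J^-(\lambda)$, and then $n$ large. By Thomson's principle, the column has conductance at least $(\lambda-C\eps)k^{d-1}/n$ with probability at least
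$$
\exp\big(-(J^-(\lambda)+C\eps)\,nk^{d-1}\big).
$$

Finally we fill a fraction $t$ of the cross-section of $[0,n]^d$ with disjoint columns built for $\lambda_1$, and the rest with columns built for $\lambda_2$. The columns are independent, and their conductances add up to a lower bound for $n^{d-2}\kappa_n$. Letting $n\to\infty$ and then $\eps\to0$, we obtain \eqref{convex}.
\end{proof}

\end{document}
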